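\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\dd}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Invariants of Poisson singularities]{$C^\infty$ invariants of Poisson singularities of real rank one}
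\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify germs of smooth Poisson structures whose linear part is
$\mathfrak{sl}_2(\R)$, $\mathfrak{so}(2n,1)$, $\mathfrak{sp}(n,1)$ $(n\ge2)$ or
$\mathfrak f_{4(-20)}$. In the last three cases the action variables, that is, the
symplectic areas of spheres in the leaves, are a complete set of invariants, and we
determine the moduli space. For $\mathfrak{sl}_2(\R)$ a complete invariant is the
conjugacy class of a holonomy germ; this answers a question of M\u{a}rcu\c{t} and Zeiser
in the negative. Both results rest on a determinacy theorem that holds for every
semisimple Lie algebra.

\smallskip\noindent
\textit{Keywords}: Poisson structures; action variables; Moser's path method; normal forms.
\end{abstract}

\maketitle

\section{Introduction and summary of the results}

This paper is about the local classification of smooth Poisson structures. By
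Weinstein's splitting theorem \cite{W83}, it is enough to consider structures that vanish
at the origin. The linear part of such a structure is the Lie--Poisson structure $\pi_0$
of a Lie algebra $\fg$, and the basic case is that of a real semisimple $\fg$. We identify
$\fg^*$ with $\fg$ by the Killing form $\kappa$, so that the leaves of $\pi_0$ are the
orbits of the connected adjoint group $G$. A function or tensor is \textit{flat} on a set
if its Taylor series vanishes at every point of that set.

\begin{definition}
A \textit{Poisson germ of type $\fg$} is a germ at $0\in\fg$ of a $C^\infty$ Poisson
structure that vanishes at $0$ and has linear part $\pi_0$. Two such germs are
\textit{equivalent} if they are related by a diffeomorphism germ $\Phi$ of $(\fg,0)$ with
$\dd\Phi(0)=\id$.
\end{definition}

\begin{remark}\label{rem/out}
Every inner automorphism of $\fg$ is the linear part of a composition of Hamiltonian
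flows. Dropping the condition $\dd\Phi(0)=\id$ therefore divides the set of equivalence
classes by the finite group $\mathrm{Aut}(\fg)/G$.
\end{remark}

In the formal and analytic categories there is only one equivalence class
\cite{W83,C84}. In the smooth category this remains true for compact $\fg$, by Conn's
theorem \cite{C85}, and for $\mathfrak{sl}_2(\mathbb C)$, by a theorem of M\u{a}rcu\c{t}
and Zeiser \cite{MZ2}. Non-linearizable germs are known for $\mathfrak{sl}_2(\R)$
\cite{W83}, in real rank at least two \cite{W87}, and in real rank one when the maximal
compact subalgebra has a centre \cite[Theorem 4.3.2]{DZ}. For the other algebras of real
rank one, Dufour and Zung conjectured that there is a single class; see \cite{DZ,MZ2}.

These results concern the existence of a second class. To our knowledge, the set of all
classes has not been determined for any semisimple algebra that has more than one. The
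closest results are for $\mathfrak{sl}_2(\R)$. The underlying singular foliations were
studied through their holonomy by Roussarie \cite{Rou} and Moussu \cite{Mou}.
M\u{a}rcu\c{t} and Zeiser \cite{MZ1} computed the infinitesimal deformations, realised
them by rotation-invariant Poisson structures, and asked whether every germ is isomorphic
to one of these. For a global problem of a similar kind, on the unit sphere of a compact
Lie algebra, see \cite{Ma}.

We solve the classification problem for $\mathfrak{sl}_2(\R)$ and for the following
algebras. Let $\fg=\fk\oplus\fp$ be a Cartan decomposition, and assume that
\begin{equation}\tag{$*$}
\fg\text{ has real rank one},\quad \fk\text{ is semisimple},\quad
\operatorname{rank}\fk=\operatorname{rank}\fg .
\end{equation}
This means that $\fg$ is $\mathfrak{so}(2n,1)$ or $\mathfrak{sp}(n,1)$ with $n\ge2$, or
$\mathfrak f_{4(-20)}$, or the sum of one of these and a compact semisimple algebra. Let
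$K\subset G$ correspond to $\fk$, and let $T\subset K$ be a maximal torus with Lie algebra
$\ft$ and Weyl group $W_K$. Each root $\alpha$ of $(\fg,\ft)$ defines a mirror
$H_\alpha\subset\ft$ and a reflection $s_\alpha$.

Call a Poisson germ \textit{standard} if

\begin{itemize}
\item[i)] it is obtained from $\pi_0$ by adding to the symplectic forms of the orbits a
$K$-invariant smooth $2$-form that is flat at $0$ and closed on each orbit;
\item[ii)] the action of $K$ has an equivariant momentum map $\mu\colon\fg\to\fk$.
\end{itemize}

The map $\mu$ is unique, and it restricts to a diffeomorphism germ
$I\colon(\ft,0)\to(\ft,0)$ (Lemma~\ref{lemma/moment}). We call $I$ the \textit{action map}.
For regular $x\in\ft$, the vector $I(x)\in\ft\simeq H^2(K/T;\R)$ lists the symplectic areas
of the $2$-spheres in the leaf through $x$. Finally, a diffeomorphism germ $\rho$ of
$(\ft,0)$ \textit{respects the mirrors} if $\rho\circ s_\alpha-s_\alpha\circ\rho$ is flat
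on $H_\alpha$ for every root $\alpha$. Such germs form a group. Our first main result is
proved in Sections~\ref{sec/normal} and~\ref{sec/actions}.

\begin{theorem}\label{theorem/actions}
Let $\fg$ satisfy $(*)$. Every Poisson germ of type $\fg$ is equivalent to a standard one.
Two standard germs with action maps $I_1$ and $I_2$ are equivalent if and only if
$I_1=I_2\circ\rho$ for a germ $\rho$ that respects the mirrors. In particular, a standard
germ is linearizable if and only if its action map respects the mirrors.
\end{theorem}

We also determine which invariants occur. The mirrors cut $\ft$ into relatively open
cones, called \textit{faces}. The centraliser of a face $S$ in $\fg$ is
$\fl=\fz\oplus\fh$, where $\fz$ is the span of $S$ and $\fh$ is semisimple. Let $\fc$ be
the centre of $\fk\cap\fh$. It is a line if $\fh$ has an ideal $\mathfrak{su}(k,1)$,
$k\ge1$, and is zero otherwise. Let $q=(q_1,\dots,q_r)$ be homogeneous generators of the
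invariant polynomials on $\fh$. For $S\ne\{0\}$, consider formal series
\[
\chi=\sum_{k\in\mathbb N^r}\chi_k(z)\,q^k ,
\]
whose coefficients are smooth $\fc$-valued functions on a common neighbourhood of $0$ in
$\overline S$, flat on $\partial S=\overline S\setminus S$. Let $\mathcal M_S$ be the space
of germs of such series at $z=0$.

\begin{theorem}\label{theorem/moduli}
Let $\fg$ satisfy $(*)$, and let $S_1,\dots,S_p$ represent the $W_K$-orbits of non-zero
faces. Every Poisson germ of type $\fg$ is equivalent to exactly one of the normal forms
\[
\pi_\chi,\qquad \chi\in\mathcal M_{S_1}\times\dots\times\mathcal M_{S_p},
\]
constructed in Subsection~\ref{subsec/forms}.
\end{theorem}

A face that is open in the mirror of a non-compact root has $\fh=\mathfrak{su}(1,1)$. So
under $(*)$ the moduli space is infinite-dimensional, contrary to the conjecture recalled
above.

\begin{example}
For $\mathfrak{so}(4,1)$, the mirrors are $x_1=\pm x_2$ (compact roots) and the two axes
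(non-compact roots). Only the face $\{x_1>0,\ x_2=0\}$ contributes. A complete invariant is
a sequence of functions $\chi_k$ on an interval $[0,\varepsilon)$, flat at $0$. Along this
face, the action map of the normal form has the Taylor series
\[
I(x_1,x_2)=\Bigl(x_1,\ x_2+\sum_{k\ge0}\chi_k(x_1)\,x_2^{2k}\Bigr).
\]
The singular leaf through $(x_1,0)$ retracts onto $S^2\times S^2$, and the areas of the two
spheres are proportional to $x_1\pm\chi_0(x_1)$.
\end{example}

For $\mathfrak{sl}_2(\R)$ the leaves carry no $2$-cycles, but some of them carry a
$1$-cycle. Let $\mathcal D$ be the group of germs at $0$ of diffeomorphisms $h$ of
$[0,\infty)$ with $h-\id$ flat at $0$. In Section~\ref{sec/sl2} we prove the following.

\begin{theorem}\label{theorem/sl2}
Holonomy gives a bijection between the equivalence classes of Poisson germs of type
$\mathfrak{sl}_2(\R)$ and the conjugacy classes of $\mathcal D$. Some of these germs are not
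isomorphic to any of the rotation-invariant structures of \cite{MZ1}.
\end{theorem}

\begin{remark}
We do not classify the germs of other types, such as $\mathfrak{su}(n,1)$ with $n\ge2$ or
algebras of higher real rank. The determinacy result, Theorem~\ref{theorem/flat}, holds for
all of them.
\end{remark}

Theorem~\ref{theorem/actions} is modelled on, and our method resembles, the work of Kudryavtseva and Martynchuk \cite{KM}, who proved
that the action variables are complete $C^\infty$ invariants of parabolic orbits of
integrable systems (see also \cite{CV}). They treat Moser's path method as a transport
equation, remove the Taylor series of its right-hand side by explicit moves, and integrate
the remainder along characteristics. Here the Taylor series is taken along the set of
normal elements of $\fg$. We remove it one stratum at a time, and the actions appear as the
only obstruction. The remainder is integrated along the trajectories of the Kempf--Ness
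flow. This flow was used for the linearised problem in \cite{MZ1,MZ2}. We apply it directly
to the non-linear problem, so the Nash--Moser method enters only through the Levi
decomposition theorem of Monnier and Zung \cite{MoZ}.

\section{Preliminaries on Moser's path method}\label{sec/prelim}

In this section we work near the origin of a Euclidean space $E$. All Poisson structures
vanish at the origin, and neighbourhoods are shrunk without mention.

\subsection{Moves and a transport equation}

We view a bivector $\pi$ as the map $(\pi a)^i=\pi^{ij}a_j$ from covectors to vectors, with
graph $\Gamma_\pi=\{(\pi a,a)\}$. The symplectic form of a leaf is defined by
$i_{\pi a}\omega=a$. For a smooth map $\gamma$ and a $2$-form $B$, put
\[
\gamma^!\Gamma=\{(u,\gamma^*a):(\dd\gamma\,u,a)\in\Gamma\},\quad
\Gamma^B=\{(u,a+i_uB):(u,a)\in\Gamma\}.
\]
The pull-back $\gamma^!\Gamma_\pi$ is a field of maximal isotropic subspaces for the
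quadratic form $a(u)$. It is smooth where $\gamma$ is transverse to the leaves. Near $0$,
$\Gamma_\pi^B$ is the graph of the gauge transform \cite{SW}
\begin{equation}\label{eq/gauge}
\pi^B=\pi(1+B\pi)^{-1}=(1+\pi B)^{-1}\pi .
\end{equation}
Passing to $\pi^B$ adds $B$ to the symplectic form of each leaf. So $\pi^B$ is Poisson if
$B$ is closed on the leaves.

\begin{lemma}\label{lemma/move}
Let $\theta$ be a $1$-form with $\theta(0)=0$. There is a diffeomorphism germ $\Xi$ with
$\Xi^*\pi^{\dd\theta}=\pi$. It fixes the zeros of $\theta$, the difference $\Xi-\id$ is flat
wherever $\theta$ is flat, and $\Xi$ commutes with the symmetries of $(\pi,\theta)$.
\end{lemma}

\begin{proof}
Integrate the vector field $-\pi^{s\,\dd\theta}\theta$ from $s=0$ to $s=1$. On each leaf this
is Moser's argument for the path $\omega+s\,\dd\theta$.
\end{proof}

Now let $\gamma_t\colon U\to E$ and $\lambda_t\colon U\to E^*$ be smooth families of maps with
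\begin{equation}\label{eq/path}
\partial_t\gamma_t(m)=\pi(\gamma_t(m))\,\lambda_t(m),
\end{equation}
and put $\vartheta_t=\lambda_t\cdot\dd\gamma_t$, a $1$-form on $U$. For fixed $m\in U$ and
$u\in T_mU$, consider the linear transport equation
\begin{equation}\label{eq/transport}
\dot a_k=(\dd\lambda_t\,u)_k-\partial_k\pi^{ij}(\gamma_t)\,a_i\lambda_j
\end{equation}
for a covector $a=a(t)$.

\begin{lemma}\label{lemma/transport}
If $a$ solves \eqref{eq/transport}, then $b=\dd\gamma_t\,u-\pi(\gamma_t)a$ solves
$\dot b^i=\partial_k\pi^{ij}(\gamma_t)\,b^k\lambda_j$. If $b=0$, then
$\partial_t(\gamma_t^*a)=i_u\dd\vartheta_t$. Consequently,
\begin{equation}\label{eq/pullback}
\gamma_1^!\Gamma_\pi=(\gamma_0^!\Gamma_\pi)^{\dd\vartheta},\qquad
\vartheta=\int_0^1\vartheta_t\,\dd t .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq/path}, the vector $w=\dd\gamma_t\,u$ solves
\[
\dot w^i=\partial_k\pi^{ij}w^k\lambda_j+\pi^{ij}(\dd\lambda_t\,u)_j .
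\]
The vector $\pi(\gamma_t)a$ solves the same equation, by \eqref{eq/transport} and the Jacobi
identity
$\pi^{kl}\partial_k\pi^{ij}+\pi^{ki}\partial_k\pi^{jl}+\pi^{kj}\partial_k\pi^{li}=0$.
This proves the first claim. If $b=0$, then for $u'\in T_mU$ the terms containing
$\partial\pi$ cancel in
\[
\partial_t(a\cdot\dd\gamma_t\,u')
=\dd\lambda_t\,u\cdot\dd\gamma_t\,u'-\dd\lambda_t\,u'\cdot\dd\gamma_t\,u
=\dd\vartheta_t(u,u').
\]
Since $b$ vanishes at one time if and only if it vanishes at all times,
\eqref{eq/pullback} follows.
\end{proof}

\subsection{Removing a Taylor series along a stratum}

A \textit{Nash} map or submanifold is one that is smooth and semialgebraic. Let
$A\ni0$ be a closed semialgebraic set. Let $\Sigma$ be a Nash submanifold disjoint from $A$
such that $A\cup\Sigma$ is closed, and put $d=\dist(\cdot,A)$. A smooth function defined near
$\Sigma$ is \textit{moderate} if each of its derivatives is $O(d^{-k})$ on $\Sigma$ for some
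$k$. It is \textit{negligible} if each derivative is $O(d^k)$ on $\Sigma$ for all $k$. These
estimates are required on a fixed ball about $0$. We use three standard facts.

\begin{itemize}
\item[(a)] A continuous semialgebraic function on $\Sigma$ is $O(d^{-k})$ for some $k$. In
particular, Nash functions are moderate.
\item[(b)] A smooth function that is flat on $\overline\Sigma\cap A$ is negligible.
\item[(c)] A negligible function has the same Taylor series along $\Sigma$ as some smooth
function on a ball that is flat on $A$.
\end{itemize}

Facts (a) and (b) are forms of \L ojasiewicz's inequality \cite[Section 2.6]{BCR}. Fact (c)
follows from Whitney's extension theorem and the generalised Hestenes lemma
\cite[Section 3]{BMP}. For compact semialgebraic sets $A\subset X$, that lemma says that a
field of Taylor series on $X$ is a Whitney field if it is one on $X\setminus A$ and its
coefficients are continuous on $X$ and vanish on $A$. By averaging, (c) also holds
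equivariantly for a compact group.

The next lemma is a quantitative form of the normal form theorems around transversals
\cite{FM,BLM}.

\begin{lemma}\label{lemma/transversal}
Let $N\supset\Sigma$ be a Nash submanifold, and let $\pi,\pi'$ be Poisson germs with
$\pi-\pi'$ flat on $A$. Suppose that
\begin{itemize}
\item[\rm i)] for $n\in\Sigma$, the map $\pi'(n)\colon E^*\to E/T_nN$ has a right inverse of
norm $O(d^{-k})$ for some $k$;
\item[\rm ii)] the pull-backs of $\Gamma_\pi$ and $\Gamma_{\pi'}$ to $N$ agree to infinite
order along $\Sigma$.
\end{itemize}
Then there is a diffeomorphism germ $\Phi$ such that $\Phi-\id$ is flat on $A$ and
$\Phi^*\pi-\pi'$ is flat on $A\cup\Sigma$. If all data are invariant under a compact
orthogonal group, then $\Phi$ can be chosen equivariant.
\end{lemma}

\begin{remark}\label{rem/transverse}
Near $0$, condition i) is unaffected by gauge transformations and by terms flat on $A$. In
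particular, both pull-backs in ii) are smooth near $\Sigma$. By (a), condition i) holds for
$\pi_0$ whenever $N$ is transverse to the orbits along $\Sigma$.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lemma/transversal}]
Let $r$ be the orthogonal retraction of a Nash tubular neighbourhood onto $N$. For $m$ near
$\Sigma$, let $\lambda(m)$ be the covector of least norm such that
\[
\pi'(r(m))\,\lambda(m)\equiv m-r(m)\pmod{T_{r(m)}N}.
\]
It vanishes on $N$ and is moderate by i). Let $\gamma_t$ and $\gamma'_t$ solve
\eqref{eq/path} for $\pi$ and $\pi'$ respectively, with $\lambda_t=\lambda$ and
$\gamma_0=\gamma_0'=r$. Let $\vartheta$ and $\vartheta'$ be the corresponding forms in
\eqref{eq/pullback}.

Both families fix $N$ pointwise. Since $\lambda(n)=0$ for $n\in\Sigma$, each derivative of
$\gamma_t$ at $n$ is a universal polynomial in $t$ and in the derivatives of $r,\lambda,\pi$
at $n$. The same polynomials give the derivatives of $\gamma_t'$. Hence $\gamma_1'$ is
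moderate, while $\gamma_1-\gamma_1'$ and $\vartheta-\vartheta'$ are negligible. The
differential $\dd\gamma_1'(n)$ is the identity on $T_nN$ and on $E/T_nN$, so its determinant
is $1$. Thus $\gamma_1'$ has a moderate inverse near $\Sigma$. Put
\[
\Psi=\gamma_1\circ(\gamma_1')^{-1},\qquad \theta=(\gamma_1')_*(\vartheta-\vartheta').
\]
Then $\Psi-\id$ and $\theta$ are negligible and vanish at the points of $\Sigma$. By
\eqref{eq/pullback} and ii), $\Psi^*\pi-\pi'^{\,\dd\theta}$ is flat on $\Sigma$. Using (c),
replace $\Psi-\id$ and $\theta$ by smooth germs that are flat on $A$ and have the same Taylor
series along $\Sigma$. Then $\Psi^*\pi-\pi'^{\,\dd\theta}$ is flat on $A\cup\Sigma$. Take
$\Phi=\Psi\circ\Xi$, with $\Xi$ given by Lemma~\ref{lemma/move} for $(\pi',\theta)$.
\end{proof}

We also need formal linearization \cite{W83} in a form that allows parameters.

\begin{lemma}\label{lemma/formal}
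Let $\fh$ be semisimple and let $H$ be a compact group of automorphisms of $\fh$. Let $P$ be
a formal Poisson structure on $\fh$ that vanishes at $0$ and whose linear part is close to
the Lie--Poisson structure. Then a formal change of coordinates takes $P$ to the Lie--Poisson
structure. It can be chosen so that each of its coefficients is a fixed smooth function of
finitely many coefficients of $P$. It is $H$-equivariant if $P$ is $H$-invariant, and tangent
to the identity if the linear parts agree.
\end{lemma}

\begin{proof}
Since $H^2(\fh,\fh)=0$, every nearby Lie bracket is obtained from that of $\fh$ by the
exponential of a unique small element of an $H$-invariant complement to $\ad\fh$ in
$\mathfrak{gl}(\fh)$, and this element depends smoothly on the bracket \cite{NR}. This
normalises the linear part. The lowest non-linear term is then a $2$-cocycle with values in
some $S^k\fh$. By Whitehead's lemma it is a coboundary. Remove it using a fixed
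$H$-equivariant right inverse of the coboundary operator, and continue by induction on $k$.
\end{proof}

\section{The flat remainder}\label{sec/flat}

In this section $\fg=\fk\oplus\fp$ is any real semisimple Lie algebra. We write $m=x+y$ with
$x\in\fk$, $y\in\fp$, and use the norm $|m|^2=\kappa(y,y)-\kappa(x,x)$. For this norm $\ad x$
is skew-symmetric and $\ad y$ is symmetric. Put
\[
\nu(m)=[x,y],\qquad \Lambda=\{\nu=0\},\qquad V(m)=-[\nu(m),m].
\]
Thus $\Lambda$ is the set of normal elements. The flow $\phi_t$ of $V$ is the Kempf--Ness
flow; see \cite{Ne,RS}.

\begin{theorem}\label{theorem/flat}
Let $\pi'$ be a Poisson germ of type $\fg$ such that $V=\pi'\lambda$ for a smooth $1$-form
$\lambda$ with $|\lambda|\le C|\nu|$. If $\pi$ is a Poisson germ and $\pi-\pi'$ is flat on
$\Lambda$, then $\Phi^*\pi=\pi'$ for a diffeomorphism germ $\Phi$ with $\Phi-\id$ flat on
$\Lambda$.
\end{theorem}

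Since $\pi_0\,\kappa(\xi,\cdot)=[\xi,m]$, formula \eqref{eq/gauge} shows that every Poisson
gauge transform of $\pi_0$ can serve as $\pi'$. We first estimate the flow.

\begin{lemma}\label{lemma/flow}
For $t\ge0$, the flow $\phi_t$ maps each ball about $0$ into itself. On the unit ball,
\[
|\nu(\phi_tm)|\le\min\{|\nu(m)|,\ C/(1+t)\},
\]
and each derivative of $\phi_t$ is bounded by a polynomial in $t$.
\end{lemma}

\begin{proof}
For $v\in\fp$ we have $\langle[v,m],m\rangle=2\langle v,\nu\rangle$. Taking $v=\nu$ shows that
$|m|$ does not increase along the flow. Differentiating the same identity in $m$ gives
\begin{equation}\label{eq/convex}
\langle\dd\nu([v,m]),v\rangle=|[v,m]|^2\ge0,\qquad v\in\fp .
\end{equation}
In particular, $\partial_t|\nu|^2=-2|[\nu,m]|^2$ along the flow.

We claim that $|[\nu,m]|^2\ge c|\nu|^3$, an inequality of the kind considered in \cite{Ne}.
Let $M=\ad m$ and $Q=[M,M^*]=2\ad\nu$. The spectrum of $Q$ is real and symmetric and contains
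$0$. Let $e$ be its maximum, and assume $e>0$. The spectrum has a gap of length at least
$e/\dim\fg$ in $[0,e]$. Let $\Pi$ be the spectral projector for the part above this gap. In
the Hilbert--Schmidt norm,
\[
e\le\operatorname{tr}\Pi Q=\|\Pi M(1-\Pi)\|^2-\|(1-\Pi)M\Pi\|^2
\le\frac{(\dim\fg)^2}{e^2}\,\|[Q,M]\|^2 .
\]
This proves the claim. Hence $\partial_t|\nu|\le-c|\nu|^2$, which gives the bound on $\nu$.

Write $\phi_tm=g_tm$, where $g_t\in G$ solves $\dot g=-(\ad\nu)g$, $g_0=1$. Then $\|g_t\|$
grows at most polynomially. Vary $m$ in a direction $u$, and write the variation of $g_t$ as
$(\ad\zeta)g_t$. Then $\dd\phi_t\,u=g_tu+[\zeta,\phi_tm]$ and, since $\nu$ is $K$-equivariant,
\[
\dot\zeta=-[\nu,\zeta]-\dd\nu(g_tu)-[\zeta_\fk,\nu]-\dd\nu([\zeta_\fp,\phi_tm]).
\]
By \eqref{eq/convex},
$\partial_t|\zeta|^2\le C|\zeta|^2/(1+t)+C\|g_t\|\,|u|\,|\zeta|$. So $\zeta$ and $\dd\phi_t$
grow at most polynomially. A higher derivative of $\phi_t$ solves the variational equation
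with a forcing term that is polynomial in the lower derivatives. The propagator of this
equation from time $s$ to time $t\ge s$ is $\dd\phi_{t-s}(\phi_sm)$, so induction on the
order completes the proof.
\end{proof}

The next argument resembles the scattering proof of Sternberg's theorem \cite{Nel}. The
inverse of $\dd\phi_t$ may grow exponentially, so we do not try to conjugate two flows.
Instead, we drive both Poisson structures by the same covector.

\begin{proof}[Proof of Theorem~\ref{theorem/flat}]
Let $m$ range over a small ball, and put $\lambda_t(m)=\lambda(\phi_tm)$. Then $\phi_t$ solves
\eqref{eq/path} for $\pi'$. Moreover, $|\lambda_t|\le C/(1+t)$, and the derivatives of
$\lambda_t$ grow at most polynomially. Call a function of $(t,m)$ \textit{rapid} if it and all
its $m$-derivatives are $O(|\nu(m)|^k(1+t)^{-k})$ for every $k$. By \L ojasiewicz's
inequality, $\dist(\cdot,\Lambda)$ is bounded by a constant times a positive power of $|\nu|$.
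So Lemma~\ref{lemma/flow} shows that $f\circ\phi_t$ is rapid whenever $f$ is flat on $\Lambda$.

We look for a solution $\gamma_t=\phi_t+w_t$ of \eqref{eq/path} for $\pi$, with $w$ rapid.
Extend $\pi$ to a compactly supported bivector field. The equation is
\[
\dot w=F(t,m,w):=\bigl(\pi(\phi_t+w)-\pi'(\phi_t)\bigr)\lambda_t .
\]
Here $|\partial_wF|\le C/(1+t)$, all derivatives of $F$ in $(m,w)$ grow at most polynomially,
and $F(t,m,0)$ is rapid. By Gronwall's inequality, the solution on $[0,R]$ with $w_R=0$
satisfies
\[
|w_t|\le\int_t^\infty(1+s)^C\,|F(s,m,0)|\,\dd s .
\]
Each $m$-derivative of $w$ solves a linear equation with coefficient $\partial_wF$, whose
forcing term is rapid by induction on the order. So these solutions are rapid uniformly in
$R$, and a subsequence converges as $R\to\infty$ to a smooth rapid solution. For small $m$,
the path $\gamma_t(m)$ stays in the region where $\pi$ is Poisson. The map $\gamma_0$ differs
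from the identity by a term flat on $\Lambda$.

Fix $m$ and $(u,a'(0))\in\Gamma_{\pi'}$ at $m$. Let $a'(t)$ solve \eqref{eq/transport} for
$(\pi',\phi_t)$. It grows at most polynomially, and $\dd\phi_t\,u=\pi'a'$ by
Lemma~\ref{lemma/transport}. The coefficients of \eqref{eq/transport} for $(\pi,\gamma_t)$ and
for $(\pi',\phi_t)$ differ by rapid terms. Integrating from infinity as above, we find a
solution $a(t)$ of the former equation such that $a-a'$ decays faster than any power of $t$.
Then $b=\dd\gamma_t\,u-\pi a$ decays in the same way. It solves a homogeneous linear equation
with coefficient $O(1/(1+t))$, so $b=0$. Lemma~\ref{lemma/transport} now gives
\[
\partial_t(\gamma_t^*a-\phi_t^*a')=i_u\dd(\lambda_t\cdot\dd w_t).
\]
The expression under $\partial_t$ tends to zero as $t\to\infty$. Therefore
\[
\gamma_0^*a(0)=a'(0)+i_u\dd\theta,\qquad
\theta=-\int_0^\infty\lambda_t\cdot\dd w_t\;\dd t .
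\]
This says that $\gamma_0^*\pi=\pi'^{\,\dd\theta}$. The form $\theta$ is flat on $\Lambda$, and
Lemma~\ref{lemma/move} finishes the proof.
\end{proof}

\section{Poisson germs of type $\mathfrak{sl}_2(\R)$}\label{sec/sl2}

We first apply the method in dimension three. Let $x$ be a linear coordinate on $\fk$, let
$(r,\varphi)$ be polar coordinates on $\fp$, and put $f=r^2-x^2$. With a suitable scaling,
$\pi_0=\partial_\varphi\wedge\partial_x$ in the coordinates $(f,\varphi,x)$. The set $\Lambda$
is the union of the axis $\fk$ and the plane $\fp$, and $V$ is a constant multiple of
$xr^2\partial_x$.

For a smooth function $\eta(f,\varphi)$ on $\R\times S^1$ that vanishes for $f\le0$, put
\[
\pi_\eta=(\partial_\varphi+\eta\,\partial_f)\wedge\partial_x .
\]
The two vector fields commute, so $\pi_\eta$ is Poisson. Since $r^2\ge f$ and $\eta$ is flat
on $\{f=0\}$, the difference $\pi_\eta-\pi_0$ is smooth on $\fg$ and flat on $\{f\le0\}$. Let
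$F_\varphi$ be the flow of $\dd f/\dd\varphi=\eta$ from time $0$ to time $\varphi$. The
\textit{holonomy} of $\pi_\eta$ is $h_\eta=F_{2\pi}\in\mathcal D$. The rotation-invariant
structures of \cite{MZ1}, which go back to Weinstein's example \cite{W83}, are those with
$\eta$ independent of $\varphi$.

\begin{proposition}\label{prop/sl2}
Every Poisson germ of type $\mathfrak{sl}_2(\R)$ is equivalent to some $\pi_\eta$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma/formal} and Borel's lemma, we may assume that $\pi-\pi_0$ is flat at $0$.
By Remark~\ref{rem/transverse}, the leaves of $\pi$ are transverse to the punctured axis and
to the punctured plane. They are surfaces, so they meet the axis in points and the plane in
curves. The pull-back of $\Gamma_\pi$ to the axis is thus its cotangent bundle. The pull-back
to the plane is the sum of a line field and its annihilator.

This line field is spanned by $\pi\,\dd x$, which differs from $\partial_\varphi$ by a term
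flat at $0$. As $f=r^2$ on the plane, it is spanned by $\partial_\varphi+\eta\,\partial_f$ for
some $\eta$ as above. So $\pi$ and $\pi_\eta$ have the same pull-backs to
$\Lambda\setminus\{0\}$. Lemma~\ref{lemma/transversal}, with $A=\{0\}$ and
$N=\Sigma=\Lambda\setminus\{0\}$, makes $\pi-\pi_\eta$ flat on $\Lambda$. (It is immaterial
there that the components of $N$ have different dimensions.) Finally,
Theorem~\ref{theorem/flat} applies to $\pi'=\pi_\eta$, with $\lambda$ a constant multiple of
the smooth form $xr^2\dd\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem/sl2}]
Every $h\in\mathcal D$ is a holonomy: take $F_\varphi=\id+\sigma(\varphi)(h-\id)$, where
$\sigma=0$ near $0$ and $\sigma=1$ near $2\pi$.

Suppose that $g\circ h_\eta=h_{\eta'}\circ g$ with $g\in\mathcal D$, and let $F'_\varphi$ be
the flow for $\eta'$. The map
\[
(f,\varphi,x)\mapsto(F'_\varphi\circ g\circ F_\varphi^{-1}(f),\varphi,x)
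\]
is well defined for $\varphi\in S^1$. It extends smoothly by the identity to $\{f\le0\}$ and
takes $\pi_\eta$ to $\pi_{\eta'}$.

Conversely, let $\Phi$ be an equivalence from $\pi_\eta$ to $\pi_{\eta'}$. Its Taylor series
at $0$ is the exponential of a formal vector field preserving $\pi_0$. This field is
Hamiltonian by Whitehead's lemma, so $f\circ\Phi-f$ is flat at $0$. Hence $\Phi$ maps the
punctured plane into $\{f>0\}$. On the plane, $\varphi\circ\Phi-\varphi$ is a smooth function
of $(r,\varphi)$ that vanishes for $r=0$. The map $(f,\varphi)\circ\Phi$ takes solutions of
$\dd f/\dd\varphi=\eta$ to solutions of $\dd f/\dd\varphi=\eta'$. Let $g(s)$ be the value at
$\varphi=0$ of the image of the solution with initial value $s$. Then $g(r^2)-r^2$ is smooth
and flat at $r=0$, so $g\in\mathcal D$. Following one full turn gives
$g\circ h_\eta=h_{\eta'}\circ g$. Together with Proposition~\ref{prop/sl2}, this proves the
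first assertion.

If $\eta$ does not depend on $\varphi$, then $h_\eta$ lies in a smooth flow. This property is
preserved by conjugation. It is also preserved by the outer automorphism
$(\varphi,x)\mapsto(-\varphi,-x)$, which inverts the holonomy. Sergeraert \cite{Se}
constructed an element of $\mathcal D$ that lies in no smooth flow. By Remark~\ref{rem/out},
the corresponding germ proves the second assertion.
\end{proof}

\section{Normal forms in real rank one}\label{sec/normal}

From now on $\fg$ satisfies $(*)$. Call a Poisson germ \textit{Hamiltonian} if there is a
$K$-equivariant map $\mu\colon\fg\to\fk$ with $\pi\,\dd\mu_\xi=[\xi,m]$ for all $\xi\in\fk$,
where $\mu_\xi=\kappa(\mu,\xi)$. Such a germ is $K$-invariant. For $\pi_0$ we have $\mu=x$.

\begin{lemma}\label{lemma/moment}
If $\pi,\pi'$ are Hamiltonian and $\pi-\pi'$ is flat on a set $A$, then $\mu-\mu'$ is flat on
$A$.
\end{lemma}

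\begin{proof}
The vector field $\pi'\dd(\mu_\xi-\mu'_\xi)=(\pi'-\pi)\dd\mu_\xi$ is flat on $A$. Pairing it
with $\dd\mu'_\zeta$ and using equivariance, we see that $[\zeta,\mu-\mu']$ is flat on $A$ for
every $\zeta\in\fk$. But $\fk$ has no centre.
\end{proof}

In particular, $\mu$ is unique. By $T$-equivariance it maps $\ft$ to $\ft$, and for a standard
germ $I-\id$ is flat at $0$.

\subsection{Construction of the normal forms}\label{subsec/forms}

Let $S_0=\{0\}$, order the faces $S_1,\dots,S_p$ by dimension, and put
$A_j=K(S_0\cup\dots\cup S_j)$. These are closed semialgebraic sets, and $A_p=\fk$.

Fix $S=S_j$ with $j\ge1$, and let $\fl=\fz\oplus\fh$ be its centraliser. All points of $S$ have
the same stabiliser $L\subset G$, which is connected and has Lie algebra $\fl$. Put
$K_L=K\cap L$. For $z\in S$, let $\delta(z)$ be the least of the non-zero numbers
$|\alpha(z)|$; it is comparable to $\dist(z,\partial S)$. For $v\in\fh$, let $\varrho(v)$ be
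the spectral radius of $\ad v$ on $\fg$. Following Harish-Chandra's method of descent, put
\[
\fl_S=\{z+v: z\in S,\ v\in\fh,\ \varrho(v)<\delta(z)/3\},\qquad U_S=G\,\fl_S .
\]

\begin{lemma}\label{lemma/tube}
The map $G\times_L\fl_S\to\fg$ is a Nash diffeomorphism onto the open set $U_S$, which is
disjoint from $A_{j-1}$. For each $s>0$, the subset of $U_S$ given by $|m|\le1$,
$\delta(z)\ge s$, $\varrho(v)\le\delta(z)/4$ is compact.
\end{lemma}

\begin{proof}
The eigenvalues of $\ad(z+v)$ have modulus less than $\delta(z)/3$ on $\fl$ and greater than
$2\delta(z)/3$ on $\fl^\perp$. So the map is a local diffeomorphism. If $g(z+v)=z'+v'$, the
same gap shows that $g$ normalises $\fl$, and hence $gz=z'$. Conjugate points of one closed
Weyl chamber coincide, so $z=z'$ and $g\in L$.

Suppose that $g(z+v)\in S_i$ with $i<j$. The centre of the centraliser of $z+v$ has dimension
$\dim S_i\le\dim S$ and contains $\fz$ and $v$. Hence $v=0$. Points of $\ft$ that are conjugate
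under $G$ are conjugate under $W_K$, so $S_i\in W_KS$, a contradiction.

Finally, let $g_n(z_n+v_n)$ be a sequence in the given subset that converges in $\fg$. The
$z_n$ are bounded, so we may assume that they converge in $S$. By the spectral gap, the
projectors $g_n\Pi g_n^{-1}$ converge, where $\Pi$ is the orthogonal projector onto $\fl$. Now
$\Pi$ has minimal Hilbert--Schmidt norm in its $G$-orbit, so this orbit is closed \cite{RS}.
The stabiliser of $\Pi$ contains $L$ with finite index. Hence a subsequence of $g_nL$
converges, which proves compactness.
\end{proof}

\begin{lemma}\label{lemma/forms}
For each $\chi\in\mathcal M_S$ there are germs of an invariant $2$-form $B$ and of an
equivariant map $b\colon\fg\to\fk$, both smooth and flat on $A_{j-1}$, such that
\begin{itemize}
\item[\rm i)] on every $G$-orbit, $\dd B=0$ and $i_{[\xi,m]}B=\dd\kappa(b,\xi)$ for
$\xi\in\fk$;
\item[\rm ii)] the pull-back of $B$ to $\fl_S$ is zero, and the Taylor series of $b|_\fl$
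along $S$ is $\chi(z,q(v))$.
\end{itemize}
Here invariance and equivariance refer to $K$.
\end{lemma}

\begin{proof}
If $\chi=0$, take $B=0$ and $b=0$. Otherwise, let $e$ span $\fc$. By Borel's lemma, $\chi$ is
the Taylor series at $q=0$ of $\psi(z,q)\,e$ for a smooth function $\psi$. Put
$\Delta(z)=(\sum|\alpha(z)|^{-2})^{-1/2}$, with the sum over the roots that do not vanish on
$S$. Multiply $\psi$ by a cut-off function of the variables $q_i/\Delta^{\deg q_i}$ that
equals $1$ near $0$ and has small support. Then $\psi(z,q(v))$ is supported in
$\{\varrho(v)\le\delta(z)/4\}$. On the support, the distance from $(z,q)$ to
$\partial S\times\{0\}$ is $O(\delta)$. So all derivatives of $\psi$ are $O(\delta^k)$ for every
$k$. We regard $\psi$ as a $G$-invariant function on $U_S$.

Let $o$ be the base point of the symmetric space $G/K$. For $m=g(z+v)\in U_S$, let $g'o$, with
$g'\in gL$, be the point nearest to $o$ on the totally geodesic submanifold $gLo$. The coset
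$g'K_L$ depends smoothly and $K$-equivariantly on $m$. The dependence is semialgebraic,
because in real rank one the distance from $o$ to $g'o$ is an increasing function of $\|g'\|$.
Since $K_L$ fixes $e$, we get a $K$-equivariant Nash map
\[
J\colon U_S\to Ge,\qquad J(m)=g'e,
\]
which equals $e$ on $\fl_S$. Let $\omega_e$ be the symplectic form of the orbit $Ge$, and let
$J_\fk$ be the $\fk$-component of $J$. Put
\[
B=\psi\,J^*\omega_e,\qquad b=\psi\,J_\fk .
\]
Properties i) and ii) hold on $U_S$, because $\psi$ is constant on orbits. By the compactness
statement of Lemma~\ref{lemma/tube} and semialgebraicity, each derivative of $z$, $q(v)$, $J$
and $J^*\omega_e$ is $O(\delta^{-k})$, for some $k$, on the support of $\psi$ in the unit ball.
So all derivatives of $B$ and $b$ are $O(\delta^k)$ for every $k$. By the same compactness,
$\delta\to0$ when a point of the support approaches the complement of $U_S$. Hence $B$ and $b$,
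extended by zero, are smooth and are flat outside $U_S$.
\end{proof}

For each $j$ and each $\chi_j\in\mathcal M_{S_j}$, fix such a pair $B_j,b_j$ once and for all.
For $\chi=(\chi_1,\dots,\chi_p)$, we define the \textit{normal form}
\[
\pi_\chi=\pi_0^{B_1+\dots+B_p}.
\]
It is a standard germ, with momentum map $x+b_1+\dots+b_p$.

\subsection{Reduction to a normal form}

We keep the notation $S=S_j$. The subalgebra $\fl$ is the fixed set of the torus $\exp\fz$. So
at the points of $\fl$, a Hamiltonian germ $\pi$ is the sum of a bivector on $\fl$ and a
bivector on $\fl^\perp$. The first summand $\pi_\fl$ is a Poisson structure, as its bracket is
obtained by restricting the brackets of $\exp\fz$-invariant functions. The map $\mu|_\fl$ takes
values in $\fk\cap\fl$ and is a momentum map for $K_L$. Its $\fz$-component $\mu_\fz$ consists
of Casimir functions of $\pi_\fl$. If $\pi=\pi_0^B$, then $\pi_\fl$ is the gauge transform of
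$(\pi_0)_\fl$ by the pull-back of $B$.

\begin{lemma}\label{lemma/levi}
Let $\pi$ be Hamiltonian, let $\pi'$ be standard, and let $\pi-\pi'$ be flat on $A_{j-1}$.
There is a $K$-equivariant diffeomorphism germ $\Psi$, with $\Psi-\id$ flat on $A_{j-1}$, such
that $(\Psi^*\pi)_\fl-\pi'_\fl$ is flat on $S$ and the Taylor series of
$(\mu\circ\Psi-\mu')|_\fl$ along $S$ belongs to $\mathcal M_S$.
\end{lemma}

\begin{proof}
In the coordinates $(w,v)=(\mu_\fz,v)$ on $\fl$, the structure $\pi_\fl$ is a smooth family
$P_w$ of $K_L$-invariant Poisson structures on $\fh$. In the coordinates $(\mu'_\fz,v)$, the
structure $\pi'_\fl$ is likewise a family $P'_w$, and $P'_w(0)=0$. By Lemma~\ref{lemma/moment},
$P-P'$ is flat at $(w,0)$ for $w\in\mu'_\fz(\partial S)$.

We first find a zero of $P_w$; compare \cite{CF}. Let $v_\alpha$ be complex root coordinates on
$\fh$. At a point of $\ft\cap\fh$, the components of the momentum map of $T$ have zero
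Hamiltonian vector fields. By $T$-invariance, the only components of $P_w$ that can be non-zero
there are $f_\alpha=\{v_\alpha,v_{-\alpha}\}$. At $(w,v)=0$, the $v$-differential of $f_\alpha$
is a non-zero multiple of $\alpha$. So the equations $f_\alpha=0$, for the simple roots of
$\fh$, define a smooth function $v(w)\in\ft\cap\fh$. If $\alpha$, $\beta$ and $\alpha+\beta$ are
roots, the Jacobi identity for $v_\alpha,v_\beta,v_{-\alpha-\beta}$ is a linear relation between
$f_\alpha$, $f_\beta$ and $f_{\alpha+\beta}$. The coefficient of $f_{\alpha+\beta}$ is close to a
non-zero structure constant. By induction on the height, all $f_\alpha$ vanish at $v(w)$. Thus
$v(w)$ is a zero of $P_w$. It is fixed by $K_L$, since the action is Hamiltonian.

Apply Lemma~\ref{lemma/formal} to $P_w$ at $v(w)$ and to $P'_w$ at $0$. This gives a
$K_L$-equivariant formal isomorphism from $P'_w$ to $P_w$, with coefficients smooth in $w$. The
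same smooth formulas were applied to both families. Hence the coefficients, including $v(w)$,
differ from those of the identity by functions flat on $\mu'_\fz(\partial S)$. Borel's lemma and
averaging now give a $K_L$-equivariant diffeomorphism germ $\Theta$ of $\fl$ such that
$\mu_\fz\circ\Theta=\mu'_\fz$, the difference $\Theta-\id$ is flat on $\partial S$, and
$\Theta^*\pi_\fl-\pi'_\fl$ is flat on $\fz$.

The components of $\mu\circ\Theta-\mu'$ are Casimir functions of $\pi'_\fl$ to infinite order
along $\fz$. By \eqref{eq/gauge}, the same is true with $(\pi_0)_\fl$ in place of $\pi'_\fl$. So
the Taylor series of this map is a series in $q(v)$. It is both $K_L$-invariant and
$K_L$-equivariant, and its $\fz$-component is zero, so it takes values in $\fc$. Its
coefficients are flat on $\partial S$. Thus it belongs to $\mathcal M_S$.

By Lemma~\ref{lemma/tube}, $N=K\fl_S\simeq K\times_{K_L}\fl_S$ is a Nash submanifold. Extend
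$\Theta-\id$ equivariantly to $N$, and then to a neighbourhood by the orthogonal retraction. By
(a) and (b), the result is negligible along $\Sigma=KS$, with $A=A_{j-1}$. Fact (c) gives
$\Psi$. Being equivariant, $\Psi$ preserves $\fl$, and on $\fl$ it agrees with $\Theta$ to
infinite order along $S$.
\end{proof}

\begin{proposition}\label{prop/existence}
Every Poisson germ $\pi$ of type $\fg$ is equivalent to some $\pi_\chi$.
\end{proposition}

\begin{proof}
\textit{The origin.} We use the smooth Levi decomposition theorem \cite[Theorem 1.1]{MoZ}. For
any compact semisimple subalgebra $\fk$ of the linear part, with invariant complement $\fp$, it
gives a $C^\infty$ change of coordinates, tangent to the identity, after which the brackets
$\{x_i,x_j\}$ and $\{x_i,y_j\}$ are linear. So we may assume that $\pi$ is Hamiltonian. By
Lemma~\ref{lemma/formal}, Borel's lemma and averaging, we may also assume that $\pi-\pi_0$ is
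flat on $A_0=\{0\}$.

\textit{The strata of $\fk$.} Suppose that $\chi_1,\dots,\chi_{j-1}$ have been chosen and that
$\pi-\pi'$ is flat on $A_{j-1}$, where $\pi'=\pi_0^{B_1+\dots+B_{j-1}}$. Apply
Lemma~\ref{lemma/levi}, replace $\pi$ by $\Psi^*\pi$, and let $\chi_j$ be the resulting series.
Then replace $\pi'$ by $\pi_0^{B_1+\dots+B_j}$. By Lemma~\ref{lemma/forms}, $\pi-\pi'$ is still
flat on $A_{j-1}$, and now both $\pi_\fl-\pi'_\fl$ and $(\mu-\mu')|_\fl$ are flat on $S$.

The manifold $N=K\fl_S$ is transverse to the orbits. At $m\in\fl_S$, the pull-back of
$\Gamma_\pi$ to $N$ contains the pairs
\[
(\pi_\fl a,\ a|_{T_mN})\ \text{ with } a|_{\fl^\perp}=0,\qquad
([\xi,m],\ \dd\mu_\xi|_{T_mN})\ \text{ with }\xi\in\fk\cap\fl^\perp .
\]
As $\ad m$ is invertible on $\fl^\perp$, they span a space of dimension $\dim N$, and hence the
whole pull-back. Also, $\mu|_N$ is determined by $\mu|_\fl$. So the pull-backs of $\Gamma_\pi$
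and $\Gamma_{\pi'}$ agree to infinite order along $\Sigma=KS$. By
Lemma~\ref{lemma/transversal} and Remark~\ref{rem/transverse}, an equivariant change of
coordinates makes $\pi-\pi'$ flat on $A_j$. After $p$ steps, $\pi'=\pi_\chi$ and $\pi-\pi'$ is
flat on $\fk$.

\textit{The last stratum.} Let $N=\Sigma=\Lambda\setminus\fk$. In real rank one, $K$ is
transitive on the spheres of $\fp$. So $N$ is a vector bundle over $\fp\setminus\{0\}$, whose
fibre over $y$ is the centraliser $\fk_y$, and $\dim N=\dim\fk+1$. A point $x+y\in N$ is
semisimple, and its centraliser lies in $\fk_y\oplus\R y\subset T_{x+y}N$. Hence $N$ is
transverse to the orbits.

Both $(\mu,y)$ and $(\mu',y)$ are equivariant coordinate systems, and their difference is flat
on $\fk$. We may therefore assume that $\mu=\mu'$. The pairs $([\xi,m],\dd\mu_\xi|_{T_mN})$ with
$\xi\in\fk$ form an isotropic space of dimension $\dim N-1$. Indeed, if $\xi\ne0$ and
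$[\xi,m]=0$, then $\xi\in\fk_y\subset T_mN$, and $\dd\mu_\xi(\xi)\ne0$ because $\dd\mu$ is close
to $\dd x$. Such a space lies in exactly two maximal isotropic subspaces. Now consider the
bivectors $(1-s)\pi'+s\pi$ for $s\in[0,1]$. The pull-backs of their graphs contain this space,
and by Remark~\ref{rem/transverse} they depend continuously on $s$. So they coincide.

Lemma~\ref{lemma/transversal}, with $A=\fk$, now makes $\pi-\pi_\chi$ flat on $\Lambda$. It
remains to apply Theorem~\ref{theorem/flat}.
\end{proof}

\section{Completeness of the action variables}\label{sec/actions}

An equivalence need not commute with $K$, so the invariance of the action map requires a proof.

\begin{proposition}\label{prop/invariance}
If two standard germs $\pi_1$ and $\pi_2$ are equivalent, then $\rho=I_2^{-1}\circ I_1$ respects
the mirrors.
\end{proposition}

\begin{proof}
Let $\Phi$ be an equivalence from $\pi_1$ to $\pi_2$, and let $Q$ be the map formed by the basic
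invariant polynomials of $\fg$. We first show that
\begin{equation}\label{eq/casimirs}
Q\circ\Phi=Q\circ\rho\quad\text{on }\ft .
\end{equation}

Let $\mathcal C\subset\ft$ be an open face, so that $G\mathcal C\simeq G/T\times\mathcal C$. For
$x\in\mathcal C$ and $v\in\fp$, the function $|e^{s\ad v}x|^2$ of $s$ is convex and has a minimum
at $s=0$. Since $G/T\simeq K\times_T\fp$, the orbit $Gx$ retracts by deformation onto
$Kx\simeq K/T$, and so does its intersection with any ball about $0$ that contains $x$. On $Kx$,
the symplectic form of $\pi_i$ is the pull-back of the orbit form of $KI_i(x)$. Its class is
$I_i(x)$ under the isomorphism $H^2(K/T;\R)\simeq\ft$, which holds because $K$ is semisimple.

Let $\mathcal C_0$ be the intersection of $\mathcal C$ with a small ball, and consider the open
set of those $x\in\mathcal C_0$ for which $\Phi(x)\in G\mathcal C$. For such $x$, the set
$\Phi(Kx)$ lies in one orbit $Gx'$ with $x'\in\mathcal C$, and $\Phi$ induces a map $K/T\to G/T$.
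As $\dd\Phi(0)=\id$, this open set contains an initial segment of a ray, on which the induced map
is homotopic to the inclusion. Let $\mathcal C_1$ be the component containing this segment. For
$x\in\mathcal C_1$, comparing the symplectic classes gives $I_1(x)=I_2(x')$. So $x'=\rho(x)$, and
\eqref{eq/casimirs} holds on $\mathcal C_1$.

Let $x\in\mathcal C_0$ lie in the closure of $\mathcal C_1$. The leaf through $\Phi(x)$ has maximal
dimension, so $Q$ is a submersion there \cite{Ko}. The space $\dd\Phi(\ft)$ is complementary to
this leaf. Hence $Q\circ\Phi|_\ft$, and with it $Q\circ\rho$, has non-zero Jacobian at $x$. The
Jacobian of $Q|_\ft$ vanishes on the mirrors, so $\rho(x)\in\mathcal C$. Therefore $\Phi(x)$ is
regular and elliptic. It lies in the closure of $G\mathcal C$, and so in $G\mathcal C$. Thus
$\mathcal C_1=\mathcal C_0$. This proves \eqref{eq/casimirs}. It also shows that $\rho$ preserves
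each open face, and hence each mirror.

The components of $Q\circ\Phi$ are locally constant on the orbits. Their Taylor series at a point
of $H_\alpha$ are therefore invariant under the connected complex centraliser of that point, which
contains a representative of $s_\alpha$. By \eqref{eq/casimirs}, $Q\circ\rho$ is
$s_\alpha$-invariant to infinite order on $H_\alpha$. Choose linear coordinates $(w,a)$ on $\ft$
with $s_\alpha(w,a)=(w,-a)$. Near a generic point of $H_\alpha$, the functions $w$ and $a^2$ are
smooth functions of $Q$. So the Taylor series of $w\circ\rho$ and $(a\circ\rho)^2$ are even in $a$.
Since $a\circ\rho$ is $a$ times a unit, its Taylor series is odd. This is the required property at
generic points of $H_\alpha$, and it extends to all of $H_\alpha$ by continuity.
\end{proof}

\begin{lemma}\label{lemma/unique}
Let $I$ and $I'$ be the action maps of $\pi_\chi$ and $\pi_{\chi'}$. If $\rho=I^{-1}\circ I'$
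respects the mirrors, then $\chi=\chi'$.
\end{lemma}

\begin{proof}
Suppose that $\chi_i=\chi_i'$ for $i<j$, and put $S=S_j$ and $\tau=\chi_j'-\chi_j$. The maps $b_i$
with $i>j$ are flat on $S$. So, as Taylor series along $S$,
\[
I(\rho(z+v))=I(z+v)+\tau(z,q(v)),\qquad v\in\ft\cap\fh .
\]
Let $W_S$ be the group generated by the reflections that fix $S$. The series of $\rho$ is
$W_S$-equivariant. The series $\tau$ is $W_S$-invariant, and its values are orthogonal to $\fz$,
the fixed space of $W_S$.

Setting $v=0$, we get $\rho(z)\in\fz$ and $I(\rho(z))-I(z)\perp\fz$. Since $I$ is $C^1$-close to
the identity, $\rho(z)=z$ and $\tau(z,0)=0$. Suppose that $\tau(z,q(v))\ne0$ for some small $z$,
and let $\tau_k(v)$ be its lowest non-zero homogeneous part, of degree $k$. Then
\[
\rho(z+v)=z+v+\dd I(z)^{-1}\tau_k(v)+O(|v|^{k+1}).
\]
The term $\dd I(z)^{-1}\tau_k$ is both invariant and equivariant, so it takes values in $\fz$. This
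is impossible, as $\tau_k\perp\fz$ and $\dd I(z)$ is close to the identity. Hence
$\chi_j=\chi_j'$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theorem/actions} and \ref{theorem/moduli}]
By Proposition~\ref{prop/existence}, every germ is equivalent to a normal form, and normal forms
are standard. By Proposition~\ref{prop/invariance} and Lemma~\ref{lemma/unique}, the parameter
$\chi$ is unique. This proves Theorem~\ref{theorem/moduli}.

The condition in Theorem~\ref{theorem/actions} is necessary by
Proposition~\ref{prop/invariance}. Conversely, suppose that it holds for two standard germs. The
germs that respect the mirrors form a group, so by Proposition~\ref{prop/invariance} the condition
also holds for their normal forms. By Lemma~\ref{lemma/unique} these normal forms coincide, and
the two germs are equivalent.
\end{proof}

\end{document}
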